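# Classification of entire solutions for monostable reaction-diffusion systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the entire solutions of monostable cooperative reaction-diffusion systems in $\mathbb R^N$. If the critical front is pulled, these solutions correspond homeomorphically, and with preservation of order, to the finite measures on a closed ball. Point masses give the planar fronts, including those of minimal speed, and the spatially independent solutions. No concavity or KPP inequality is assumed, and the condition on the critical front is also necessary. In particular, the Hamel–Nadirashvili conjecture holds for such systems. Without any condition on the critical front, we construct superpositions of fronts of non-minimal speeds. We also treat some non-cooperative systems and discuss three models.

**AMS Subject Classifications:** 35K57; 35B08; 35C07; 35B40

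## 1 Introduction

We study entire solutions, that is, classical solutions defined for all $t\in\mathbb R$, of

$$u_t=D\Delta u+f(u),\qquad x\in\mathbb R^N,\tag{1.1}$$

where $u=(u_1,\dots,u_m)$ and $D=\operatorname{diag}(d_1,\dots,d_m)$ with all $d_i>0$. Vectors and matrices are ordered entrywise, and $\gg$ means strict inequality in every entry. We write $\wedge,\vee$ for the entrywise minimum and maximum, $\|\cdot\|$ for the sum of the absolute values of the entries, and $\mathbf 1=(1,\dots,1)$. A matrix $B$ is *cooperative* if its off-diagonal entries are nonnegative, and $s(B)$ is its spectral bound.

The simplest entire solutions joining an unstable state $0$ to a stable state $K$ are the spatially independent solutions (SIS) and the planar fronts $\phi(x\cdot\theta+ct)$, $|\theta|=1$. A *front* always has a nondecreasing profile with $\phi(-\infty)=0$ and $\phi(+\infty)=K$.

For the scalar equation with concave $f$, Hamel and Nadirashvili [7, 8] superposed these solutions by means of measures. They conjectured that every entire solution between $0$ and $K$ is a limit of such superpositions. Guo, Wang and Zhou [5] recently proved this conjecture, and parametrized the purely critical solutions by measures on the sphere. Their proof rests on differential inequalities and a nonlinear addition of solutions, both derived from the concavity of the scalar function $f$.

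For systems, the results known to us concern existence. After work on particular models such as [11], Wu and Wang [13, Theorem 2.9] superposed a SIS and finitely many fronts of non-minimal speeds for general cooperative systems. They used a sublinearity assumption, called $(A_3)$ in their paper, and raised the question of uniqueness.

Here we determine all entire solutions (Theorem 2.5 and Corollary 2.6). This goes beyond [5] in three ways: it covers systems, it replaces concavity by a necessary and sufficient condition, and it gives a bijective parametrization of the whole solution set. We also remove $(A_3)$ from the existence theory (Theorem 2.7).

The idea is to evolve $u(-T,\cdot)$ by the linearized system. This evolution may diverge like $\sqrt T$, but it converges after one applies a first-order operator that annihilates the critical exponentials. A formula for the tail of $u$ then shows that the limit determines $u$. The KPP inequality is replaced by a coercivity estimate (Lemma 2.14).

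Several tools come from earlier work. The linear evolutions, the logarithmic factor in small critical solutions and a radial comparison function also occur in [5]. We use the sliding method [1] in the time variable, as in [4], and barriers of Fife–McLeod type [3]. Replacing the nonlinearity by an absorbing moving boundary is an idea we take from [9].

Throughout Section 2 we assume:

**(H1)** For some $K\gg0$, $f\in C^2([0,K],\mathbb R^m)$, $f'(u)$ is cooperative on $[0,K]$, and $0,K$ are the only zeros of $f$ in $[0,K]$.

**(H2)** $A:=f'(0)$ is irreducible, and $s(A)>0>s(f'(K))$.

Let $M(\lambda)=s(\lambda^2D+A)$, with positive right and left eigenvectors $v(\lambda),w(\lambda)$ normalized by $\|v\|=w\cdot v=1$. The function $M$ is analytic, and it is increasing and convex in $\lambda^2$ [2]. Thus $M''>0$, and $M(\lambda)/\lambda$ attains its minimum $c_*$ over $\lambda>0$ at a single point $\lambda_*$. **We rescale $x$ and $t$ so that $\lambda_*=c_*=1$.**

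Put $v_*=v(1)$ and $w_*=w(1)$. For $k\in\mathbb R^N$ write $M(k)=M(|k|)$, and likewise for $v,w$. Then $M(k)\ge|k|$, with equality exactly when $|k|=1$. We call the critical front *pulled* if the following holds.

**(H3)** There is a front of speed $1$ with $\phi(\xi)\sim a|\xi|e^{\xi}v_*$ as $\xi\to-\infty$, for some $a>0$.

We shall see that (H3) follows from this form of the linear determinacy condition of [12]:

**(L)** $f_i(K\wedge\rho v_*)\le\rho(Av_*)_i$ whenever $0<\rho v_{*i}<K_i$.

Condition (L) holds if $f(u)\le Au$ on $[0,K]$. It is also a special case of $(A_3)$, read with exponents in $[0,\lambda_*]$ as its use in [13] requires. So we cover the irreducible case of [13, Theorem 2.9] whenever $K$ is linearly stable.

Section 2 treats cooperative systems and Section 3 non-cooperative ones. Section 4 applies the results to a buffered system, an epidemic model and a population model. Section 5 lists what remains open.

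## 2 Entire solutions for cooperative systems

### 2.1 Preliminaries

Let $\mathcal E$ be the set of entire solutions with $0\le u\le K$ and $u\not\equiv K$, with the $C^{1,2}_{\rm loc}$ topology. By parabolic estimates, $\mathcal E\cup\{K\}$ is compact and its members have uniformly bounded derivatives. Put

$$g(u)=Au-f(u)=O(\|u\|^2),\qquad e_k(t,x)=e^{k\cdot x+M(k)t}v(k).$$

The $e_k$ solve the linearized system $u_t=D\Delta u+Au$. By (H2) we can fix $p\gg0$ with $f'(K)p\ll0$. The letters $C,c_0,\eta,q$ denote positive constants that may change from line to line, and $\hat y=y/|y|$.

We use the comparison principle in its usual form. If $z\ge0$ satisfies $\partial_tz_i-d_i\Delta z_i\ge f_i(z\wedge K)$ wherever $z_i<K_i$, then $z\wedge K$ is a supersolution. The symmetric statement holds for subsolutions $z_+=z\vee0$.

**Lemma 2.1.** *Let $u,\tilde u\in\mathcal E$.*

(a) *There is $\kappa\in(0,1)$ such that $\|u(t,x)\|\ge\delta$ implies*
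$$u(t+\tau,x+y)\ge c_0\min\{1,\delta^{N+1}e^{\kappa\tau}\}\mathbf 1\qquad(\tau\ge\tau_0,\ |y|\le R),$$
*where $c_0=c_0(R,\tau_0)$ and $\tau_0>0$. Moreover $u(t+\tau,x)\to K$ as $\tau\to\infty$, at a rate depending only on $\delta$.*

(b) *$u\to0$ locally uniformly as $t\to-\infty$. If $u\ne0$, then $0\ll u\ll K$.*

(c) *If $u\le\tilde u$ and one component agrees at one point, then $u\equiv\tilde u$.*

*Proof.* (a) We have $f(u)=\int_0^1f'(\sigma u)u\,d\sigma\ge Bu$ for a constant irreducible cooperative matrix $B$. Since $\|u(t,\cdot)\|\ge\delta/2$ on a ball of radius $c_0\delta$, the bound holds for $\tau=\tau_0$.

Let $\varphi$ be the principal Dirichlet eigenfunction of a large ball, with eigenvalue $\mu$ and maximum $1$. Let $\hat v$ be the Perron vector of $A-\mu D$. For small $\kappa,\sigma_0$, the function $\sigma(\tau)\varphi\hat v$ is a subsolution whenever $\sigma'\le\kappa\sigma$ and $\sigma\le\sigma_0$. This gives the bound for all $\tau\ge\tau_0$.

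We may center this subsolution anywhere. So every limit of translates $u_j(t_j+\tau_j+\cdot,x_j+\cdot)$, with $\|u_j(t_j,x_j)\|\ge\delta$ and $\tau_j\to\infty$, lies above $\sigma_0\hat v$. The solution of $u'=f(u)$ starting from a small multiple of $v(0)$ increases to $K$, so the limit is $K$.

(b) This follows from (a) and the strong maximum principle.

(c) The difference $z=\tilde u-u\ge0$ solves a linear cooperative system whose matrix at $(t,0)$ tends to $A$ as $t\to-\infty$. By the strong maximum principle, some $z_i$ vanishes for all very negative $t$. The $i$-th equation then forces the same for each $z_j$ with $A_{ij}>0$. Irreducibility and forward uniqueness give $z\equiv0$. ∎

Let $S(s)$ be the semigroup of the linearized system. Its matrix kernel $G(s,y)\ge0$ is radial in $y$. Let $I$ be the Legendre transform of $M$, and let $k(z)=\nabla I(z)$ be the inverse of $\nabla M$. Convexity gives

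$$\begin{gathered}|z|-1\le I(z)\le|z|-1+C(|z|-1)^2,\qquad I(z)\le-M(0)(1-|z|)\ \ (|z|\le1),\\ M(k(z))-1=\beta(z)(|z|-1),\qquad\beta\asymp1\text{ on bounded sets}.\end{gathered}\tag{2.1}$$

**Lemma 2.2.** *Fix $L$. For $s>0$ and $|k|\le L$,*

$$\|G(s,y)\|\le Cs^{-N/2}\exp\Big(sM(k)-k\cdot y-\frac{|y-s\nabla M(k)|}{\sqrt s}\Big).\tag{2.2}$$

*Also,*

$$\|G\|\le Cs^{-N/2}e^{Cs-c_0|y|^2/s}\ \ (s>0),\qquad\|G\|+\|\partial_sG\|\le Ce^{s-|y|}\ \ (s\ge1).\tag{2.3}$$

*For large $s$, $|y|\le Ls$ and $k=k(y/s)$, there is a smooth radial $\gamma>0$ with*

$$G_{ij}=\big(1+O(\tfrac1s)\big)\gamma(k)s^{-N/2}e^{-sI(y/s)}v_i(k)w_j(k),\qquad\partial_sG_{ij}=\big(M(k)+O(\tfrac1s)\big)G_{ij}.\tag{2.4}$$

*The constants are uniform under small cooperative perturbations of $A$. The first bound in (2.3) holds for any cooperative matrix in place of $A$.*

*Proof.* Fourier inversion and a contour shift give

$$G(s,y)=(2\pi)^{-N}\int e^{-(k+i\zeta)\cdot y}\,e^{s[A+(k+i\zeta)\cdot(k+i\zeta)D]}\,d\zeta .$$

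By Trotter's formula, the matrix exponential is bounded entrywise in modulus by $e^{-s|\zeta|^2\min d_i}e^{s(A+|k|^2D)}$. Hence $G\le Cs^{-N/2}e^{-k\cdot y}e^{s(A+|k|^2D)}$ for every $k$. For $s\ge1$ and bounded $k$, the same argument bounds $\partial_sG$.

To get (2.2), replace $k$ by $k+e/\sqrt s$, where $e$ is the direction of $y-s\nabla M(k)$. To get (2.3), take for $k$ a small multiple of $y/s$, and then $k=\hat y$.

For (2.4), take $k=k(y/s)$. The region $|\zeta|\ge s^{-2/5}$ is negligible. On the rest, the matrix exponential is $e^{sM}vw^{\mathsf T}$, evaluated at $k+i\zeta$, up to an exponentially smaller term. The phase has a nondegenerate critical point at $\zeta=0$, so Laplace's method gives the first formula. Differentiation in $s$ inserts the factor $M(k+i\zeta)$ and gives the second. ∎

In the range of (2.4), for vectors $z\ge0$ and bounded $(t,x)$, it follows that

$$G(s+t,y-x)z=\big(1+O(\tfrac1s)\big)\|G(s,y)z\|\,e_k(t,x),\qquad\|G(s,y)z\|\asymp\|G(s,y)\|\,\|z\|,\tag{2.5}$$

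where the first relation holds in each component.

**Lemma 2.3.** *Let $\phi$ be a front of speed $c$. Then $c\ge1$. Let $\lambda_c$ be the least positive root of $M(\lambda)=c\lambda$.*

(a) *$\phi'\gg0$, and $K-\phi,\phi',\phi''$ decay exponentially at $+\infty$. For each $0<\lambda<\lambda_c$, near $-\infty$ we have $\phi_i\asymp\|\phi\|$, $\phi'\ge\lambda\phi$ and $\phi''\ge\lambda\phi'$.*

(b) *If $c=1$, there are $a\ge0$ and $b$, not both zero, such that as $\xi\to-\infty$*
$$\phi(\xi)=\big[a(-\xi v_*-v'(1))+bv_*\big]e^\xi+O(e^{(1+\eta)\xi}).\tag{2.6}$$
*This expansion can be differentiated. Moreover,*
$$\int_{\mathbb R}e^{-\xi}w_*\cdot g(\phi)\,d\xi=\tfrac12aM''(1).\tag{2.7}$$

*Proof.* (a) The strong maximum principle gives $\phi'\gg0$. Comparison of $K-\phi$ with $Ce^{-\eta\xi}p$ gives the decay at $+\infty$.

The ratio $r=\phi_i'/\phi_i$ satisfies $d_ir'\le C+cr-d_ir^2$ on all of $\mathbb R$. It is therefore bounded, since otherwise it would blow up at a finite point. So, as $\xi_j\to-\infty$, the functions $\phi(\xi_j+\cdot)/\|\phi(\xi_j)\|$ subconverge in $C^2_{\rm loc}$ to a solution $y$ of $Dy''-cy'+Ay=0$. By irreducibility, $y\gg0$.

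For any positive solution $y$ on $\mathbb R$, the number $\lambda=\inf_{i,\xi}y_i'/y_i$ is finite for the same reason. It is attained by a limit $\bar y$ of normalized translates. The nonnegative solution $\bar y'-\lambda\bar y$ then has a vanishing component at a point, so it is zero. Thus $M(\lambda)=c\lambda$. The same holds for the supremum.

Since $\phi'\ge0$, we get $c\ge1$ and $y'\ge\lambda_cy$. Applying the argument to $y'$ gives $y''\ge\lambda_cy'$. This proves (a).

(b) Now every limit satisfies $y'=y$, so $\|\phi\|=e^{(1+o(1))\xi}$. By variation of constants, $\phi$ differs from a solution of the linear equation by $O(e^{3\xi/2})$. The entrywise bound in Lemma 2.2 shows that $1$ is the only characteristic root with real part $1$. It is a double root because $M'(1)=1$ and $M''(1)>0$. This gives (2.6).

Put $F[y]=e^{-\xi}w_*\cdot(Dy'+Dy-y)$. Then $F[\phi]'=e^{-\xi}w_*\cdot g(\phi)$ and $F[\phi](+\infty)=0$. The eigenvector equations give

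$$F[e^{\lambda\xi}v(\lambda)]=e^{(\lambda-1)\xi}\,\frac{M(\lambda)-\lambda}{\lambda-1}\,w_*\cdot v(\lambda).$$

At $\lambda=1$ this vanishes and has $\lambda$-derivative $M''(1)/2$. Hence $F[\phi](-\infty)=-aM''(1)/2$. ∎

**Lemma 2.4.** *Condition (L) implies (H3).*

*Proof.* By (L), $K\wedge e^{x_1+t}v_*$ is a supersolution, so the spreading speed is at most $1$. A cooperative system whose only equilibria in $[0,K]$ are $0$ and $K$ has a front for every speed not less than its spreading speed [10]. So there is a front $\phi$ of speed $1$.

Suppose that $a=0$ in (2.6). Translate $\phi$ so that $\sup_{i,\xi}\phi_i/(e^\xi v_{*i})=1$, and put $z=e^\xi v_*-\phi\ge0$. Where $e^\xi v_{*i}<K_i$, (L) gives $z_i'-d_iz_i''\ge-Cz_i$. Elsewhere $z_i>0$. Hence $z\gg0$, so the supremum is approached at $-\infty$ and $z=o(e^\xi)$.

On a half-line $(-\infty,\xi_0]$, (L) gives $\mathcal Az:=z'-Dz''-B(\xi)z\ge0$, where $B=A+O(e^\xi)$ is cooperative. Put

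$$y_1=e^\xi v_*+e^{3\xi/2}v(\tfrac32),\qquad y_2=(-\xi v_*-v'(1))e^\xi-e^{3\xi/2}v(\tfrac32).$$

For very negative $\xi_0$, both functions are positive and $\mathcal Ay_1\ll0\ll\mathcal Ay_2$. Choose $\delta>0$ with $z(\xi_0)\gg\delta y_1(\xi_0)$. The least $\sigma\ge0$ for which $z-\delta y_1+\sigma y_2\ge0$ must be $0$, since otherwise a component would have an interior zero minimum. Thus $z\ge\delta y_1$, a contradiction. ∎

### 2.2 Main results for cooperative systems

Let $\mathcal B$ be the closed unit ball of $\mathbb R^N$. Let $\mathcal M$ be the set of finite nonnegative Borel measures on $\mathcal B$, with the weak topology. For $\nu\in\mathcal M$ and $u\in\mathcal E$, put

$$h_\nu=\int_{\mathcal B}e_k\,\nu(dk),\qquad h^T(t,\cdot)=S(t+T)u(-T,\cdot).$$

Since $\|h_\nu(0,\cdot)\|$ is the Laplace transform of $\nu$, the function $h_\nu$ determines $\nu$.

**Theorem 2.5.** *Assume (H1)–(H3).*

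(i) *Every $u\in\mathcal E$ has a* trace *$\nu=\operatorname{tr}u\in\mathcal M$, defined by*
$$(1-\partial_t)h^T\to h_\nu\quad\text{locally uniformly as }T\to\infty.$$
*The translate $u(\cdot+s,\cdot+y)$ has trace $e^{k\cdot y+M(k)s}\nu(dk)$.*

(ii) *The map $\operatorname{tr}:\mathcal E\to\mathcal M$ is a homeomorphism. Its inverse $\nu\mapsto U_\nu$ satisfies $U_\nu\le U_{\tilde\nu}$ if and only if $\nu\le\tilde\nu$.*

(iii) *There are $\epsilon_0,C>0$, independent of $\nu$, such that whenever $\epsilon=\|U_\nu(t,x)\|\in(0,\epsilon_0]$ and $\ell=\log(1/\epsilon)$,*
$$\Big\|U_\nu(t,x)-\int_0^{2\ell}e^{-\tau}h_\nu(t+\tau,x)\,d\tau\Big\|\le C\epsilon\,\ell^{-1/2}.\tag{2.8}$$

(iv) *Every $u\in\mathcal E$ satisfies $|\nabla u_i|\le\partial_tu_i$ for all $i$.*

*Conversely, assume only (H1) and (H2). If (i) holds and $\operatorname{tr}$ is an order isomorphism onto $\mathcal M$, then (H3) holds.*

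**Corollary 2.6.** *Assume (H1)–(H3), and let $a,a_j>0$.*

(a) *The solution $U_{a\delta_k}$ is a front of direction $\hat k$ and speed $M(k)/|k|$ if $k\ne0$, and a SIS if $k=0$. All fronts and SIS arise in this way.*

(b) *For distinct $k_1,\dots,k_n\in\mathcal B$, the least entire solution above $\max_jU_{a_j\delta_{k_j}}$ is $U_{\sum a_j\delta_{k_j}}$.*

(c) *The finite superpositions in (b) are dense in $\mathcal E$.*

The solutions of [13, Theorem 2.9] are, by construction, the least entire solutions above finitely many fronts and possibly a SIS. They are therefore the case $|k_j|<1$ of (b). Part (c) is the Hamel–Nadirashvili conjecture for (1.1).

**Theorem 2.7.** *Assume only (H1) and (H2). Let $c$ be the speed of some front, for instance the minimal speed. For every $\mu\in\mathcal M$ with compact support in $\{|k|<\lambda_c\}$, there is exactly one $u_\mu\in\mathcal E$ such that, for some $C,\alpha>0$,*

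$$\|u_\mu-h_\mu\|\le C\|h_\mu\|^{1+\alpha}\quad\text{on }\mathbb R\times\mathbb R^N.\tag{2.9}$$

*The map $\mu\mapsto u_\mu$ is nondecreasing.*

By uniqueness and monotonicity, point masses again give fronts or SIS. Finite sums of point masses superpose them, for arbitrary directions and arbitrary speeds greater than $c$.

### 2.3 Two comparison lemmas and the proof of Theorem 2.7

We write $u^\tau=u(\cdot+\tau,\cdot)$.

**Lemma 2.8.** *Let $u,\tilde u\in\mathcal E$. Suppose that for each $\tau_0>0$ there is $\delta>0$ such that $u\le\tilde u^\tau$ on $\{\|u\|\le\delta\}$ for all $\tau\ge\tau_0$. Then $u\le\tilde u$.*

*Proof.* Choose $\eta$ so small that $f'(z)p\le-\eta p$ for $z\in\mathcal N:=[K-\eta p,K]$.

We claim that if $u\le\tilde u^\tau$ wherever $\tilde u^\tau\notin\mathcal N$, then $u\le\tilde u^\tau$ everywhere. Put $z=(u-\tilde u^\tau)_+$. On $\{z_i>0\}$,

$$f_i(u)-f_i(\tilde u^\tau)\le f_i(u\vee\tilde u^\tau)-f_i(\tilde u^\tau)=(Bz)_i,$$

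where $B$ is cooperative and $Bp\le-\eta p$. Hence $z\le Ce^{-\eta(t-t_0)}p$ for all $t_0<t$, and $z=0$.

Take the $\delta$ corresponding to $\tau_0=1$. If $\|u(t,x)\|>\delta$, then $\|u(t',x)\|=\delta$ for some $t'<t$, and so $\|\tilde u(t'+1,x)\|\ge\delta$. By Lemma 2.1(a), $\tilde u^\tau(t,x)\in\mathcal N$ for all $\tau$ beyond a fixed value. The claim gives $u\le\tilde u^\tau$ for all large $\tau$.

Let $\tau_*\ge0$ be least such that $u\le\tilde u^\tau$ for all $\tau\ge\tau_*$. Suppose that $\tau_*>0$, and take the $\delta$ corresponding to $\tau_*/2$. There are $\tau_j\uparrow\tau_*$ and points at which $u\not\le\tilde u^{\tau_j}$, $\tilde u^{\tau_j}\notin\mathcal N$ and $\|u\|>\delta$.

Translate these points to the origin and pass to the limit. We obtain nonzero $u_\infty\le\tilde u_\infty^{\tau_*}$ in $\mathcal E$ that touch in one component. By Lemma 2.1(c) they coincide. The hypothesis then gives $u_\infty(t,0)\le u_\infty(t-\tau_*/2,0)$ for all very negative $t$. This contradicts Lemma 2.1(b). ∎

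**Lemma 2.9.** *Let $\phi$ be a front of speed $c$. There is $C_0$ with the following property. Let $b\ge C_0$, $T>0$ and $\mu\in\mathcal M$, and suppose that $h=h_\mu$ satisfies*

$$\|h(t,x)\|\le(b-t)^{-2}\quad\text{for }-T\le t\le0,\ \ |x|\le b-ct+C_0\log(b-t).$$

*If a solution $u$ with values in $[0,K]$ satisfies $u(-T,\cdot)\le h(-T,\cdot)$, then $u(0,0)\le2h(0,0)+\phi(-b)$.*

*Proof.* Let $\lambda=\lambda_c/2$, and let $e^{\lambda\psi(x)}$ be the mean of $e^{\lambda x\cdot\theta}$ over the unit sphere. The asymptotics of Bessel functions give

$$0\le\Delta\psi=\lambda(1-|\nabla\psi|^2)\le\frac C{1+|x|},\qquad|x|-C\log(2+|x|)\le\psi\le|x|.$$

Let $\chi$ be a smooth function increasing from $0$ on $(-\infty,0]$ to $1$ on $[1,\infty)$. Put $\sigma=1/(b-t)$ and

$$\zeta=\psi(x)+ct-b+\beta\log\sigma,\qquad z=\phi(\zeta)+\sigma\chi(\zeta-L)p+(1+\beta\sigma)h.$$

We choose $L$ large, then $\beta$ large, then $C_0$ large. In particular $\beta\sigma\le1$ and $b\ge2L$.

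If $\zeta\ge C\log(b-t)$, then $z\gg K$ by Lemma 2.3(a). Elsewhere $\|h\|\le\sigma^2$ by hypothesis. Let $B$ be the mean of $f'$ on the segment from $\phi(\zeta)$ to $z\wedge K$. When $z_i<K_i$, cooperativity bounds $\partial_tz_i-d_i\Delta z_i-f_i(z\wedge K)$ from below by the $i$-th component of

$$\beta\sigma\phi'+\beta\sigma^2h+(1-|\nabla\psi|^2)D(\phi''-\lambda\phi')+(1+\beta\sigma)(A-B)h+(\partial_t-D\Delta-B)(\sigma\chi p).$$

For $\zeta\ge-L$ we have $|x|\ge(b-t)/2$, so $1-|\nabla\psi|^2\le C\sigma$. There are three regions.

- For $\zeta\le-L$, the third term is nonnegative and the fifth vanishes. The fourth is $O(\sigma^2(\|\phi\|+\|h\|))$, which the first two absorb.
- For $\zeta\ge L+1$, the fifth term is at least $c_0\sigma\mathbf 1$. It absorbs the third and fourth when $L$ and $b$ are large.
- For $-L\le\zeta\le L+1$, the last three terms are $O(\sigma)$. The first absorbs them when $\beta$ is large.

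Thus $z\wedge K$ is a supersolution, and $u(0,0)\le z(0,0)\le\phi(-b)+2h(0,0)$. ∎

**Proof of Theorem 2.7.** Let $h=h_\mu\ne0$. Choose $\kappa<\lambda<\lambda_c$ with $\operatorname{supp}\mu\subset\{|k|\le\kappa\}$. Let $u^n$ solve (1.1) with $u^n(-n,\cdot)=K\wedge h(-n,\cdot)$.

Since $M(k)\ge c|k|+\eta$ on the support, a point with $\|h(t_0,x_0)\|=\epsilon$ satisfies

$$\|h(t_0+t,x_0+x)\|\le\epsilon\exp\big(\kappa(|x|+ct)_++\eta t\big)\qquad(t\le0).$$

For small $\epsilon$, Lemma 2.9 applies at $(t_0,x_0)$ with $b=\lambda^{-1}\log(1/\epsilon)$, and $\|\phi(-b)\|\le C\epsilon$. Hence $\|u^n\|\le C\|h\|$ everywhere, uniformly in $n$.

For small $\alpha>0$ we have $M((1+\alpha)k)\le(1+\alpha)M(k)-\eta$ on the support. Jensen's inequality and (2.2) then give

$$\int\|G(s,y)\|\,\|h(t-s,x-y)\|^{1+\alpha}dy\le Ce^{-\eta s}\|h(t,x)\|^{1+\alpha}.\tag{2.10}$$

Both $\|g(u^n)\|$ and $\|(h-K)_+\|$ are at most $C\|h\|^{1+\alpha}$. So Duhamel's formula gives (2.9) for $u^n$, uniformly in $n$. A subsequential limit is the required solution.

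Now let $u,\tilde u$ satisfy (2.9) for $\mu\le\tilde\mu$, and fix $\tau_0>0$. Choose $\delta_1$ so small that $u\le\tilde u^\tau$ whenever $\tau\ge\tau_0$ and $\|h_{\tilde\mu}^\tau\|\le\delta_1$. This is possible by (2.9), since $h_{\tilde\mu}^\tau\ge e^{M(0)\tau_0}h_\mu$.

If instead $\|h_{\tilde\mu}^\tau\|>\delta_1$ at a point, then this norm equalled $\delta_1/e$ at least one time unit earlier. By (2.9) and Lemma 2.1(a), $\tilde u^\tau\ge c_0\mathbf 1$ at that point. So Lemma 2.8 applies and gives $u\le\tilde u$. This proves both uniqueness and monotonicity. ∎

### 2.4 A priori estimates

In Sections 2.4–2.6 we assume (H3), and $\phi$ is the front given there. We fix $u\in\mathcal E$ with

$$0<\epsilon=\|u(0,0)\|\le\epsilon_0,\qquad\ell=\log(1/\epsilon),$$

where $\epsilon_0$ is small. Constants do not depend on $u$. Define

$$X(s)=\|h^s(0,0)\|=\int\|G(s,y)u(-s,y)\|\,dy,\qquad J(s)=\int\|G(s,y)\|\,\|u(-s,y)\|^2dy.$$

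Duhamel's formula reads

$$\partial_sh^s(t,x)=\int G(s+t,y-x)\,g(u(-s,y))\,dy.\tag{2.11}$$

In particular $|X'|\le CJ$.

**Lemma 2.10.** *For $s\ge\ell$ we have $X(s)+J(s)\le\epsilon s^q$.*

*Proof. Step 1: $u$ is small on a box.* Let $r=2\vartheta\ell$, $0\le s\le\vartheta\ell$ and $|y|\le\vartheta\ell$. From $-Cu\le f(u)\le C\|u\|\mathbf 1$ and (2.3),

$$\epsilon\ge c_0r^{-N/2}\!\int e^{-Cr-C|z|^2/r}\|u(-r,z)\|\,dz,\qquad\|u(-s,y)\|\le Cr^{-N/2}\!\int e^{Cr-c_0|y-z|^2/r}\|u(-r,z)\|\,dz.$$

Split the last integral at $|z|^2=\kappa r\ell$. Take $\kappa$ small, and then $\vartheta$ much smaller. This gives

$$\|u(-s,y)\|\le Ce^{C\vartheta\ell}\big(\epsilon^{1-C\kappa}+\epsilon^{c_0\kappa}\big)\le\epsilon^\eta.$$

*Step 2: an initial bound for $X$.* Obtain $\tilde A$ from $A$ by lowering the diagonal and the positive off-diagonal entries by $C\epsilon^\eta$. Then $f(u)\ge\tilde Au$ on the box, and $f(u)\ge\tilde Au-C\mathbf 1$ everywhere. Let $\tilde G$ be the kernel of $\tilde A$, and let $s_1=\vartheta'\ell$.

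For small enough $\vartheta'$, (2.3) shows that the region $|y|\ge\vartheta\ell$, $s\le s_1$ contributes at most $\epsilon^2$ to the Duhamel integrals. By (2.4), $\tilde G(s_1,y)\ge G(s_1,y)/2$ for $|y|\le\vartheta\ell$. Comparison with the system for $\tilde A$ gives $X(s_1)\le3\epsilon$.

*Step 3: spreading.* Fix $L$. We claim that, for large $s$ and $|y|\le Ls$,

$$\|u(-s,y)\|\ge s^{-2}\quad\Longrightarrow\quad e^{-sI(y/s)}\le\epsilon s^q.\tag{2.12}$$

By Lemma 2.1(a) and the smallness of $\epsilon$, we may assume that $|y|$ is large.

Take a nonzero $\varphi\ge0$ in $C_c^\infty(\{|x|<1\})$, and put $\Psi=(\partial_t-1)S(t)(\varphi\mathbf 1)$. By (2.1) and (2.4), there is $R$ such that, for large $t$,

$$\Psi\le0\ \ (|x|\le t-R),\qquad\Psi\ge c_0t^{-1-N/2}e^{-tI(x/t)}\mathbf 1\ \ (t+R\le|x|\le(L+2)t).$$

Comparison gives $\|\Psi\|\le C\|e_{-k}\|$ for bounded $k$. Taking $|k|=1$ shows that $\Psi_+$ is bounded. Hence $\|\Psi_+\|^2\le C\|e_{-k}\|$, and $(\delta\Psi-C\delta^2te_{-k})_+$ is a subsolution for a suitable $C$ and all small $\delta$.

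Take $\delta=s^{-2N-3}$ and start this subsolution at $(1-s,y)$. It lies below $u$ there by Lemma 2.1(a). Put $r=s-1$ if $|y|\ge s-1+R$, and $r=|y|-R-1$ otherwise. With $k=k(-y/r)$ we obtain

$$\|u(1-s+r,0)\|\ge s^{-q}e^{-rI(y/r)}.$$

In the first case this gives (2.12). In the second case $rI(y/r)\le C$ and $\tau:=s-1-r\ge1$. Lemma 2.1(a) then gives $e^{\kappa\tau}\le\epsilon s^q$. Since $e^{-sI(y/s)}\le e^{s-|y|}\le Ce^\tau$ and $\kappa<1$, (2.12) follows with a larger $q$.

*Step 4.* By (2.3), we can fix $L$ so that $\int_{|y|\ge Ls}\|G(s,y)\|\,dy\le\epsilon$ for $s\ge s_1$. Split the rest of $J$ according to whether $\|u\|\ge s^{-2}$. By (2.5) and (2.12),

$$J(s)\le Cs^{-2}X(s)+\epsilon s^q.$$

Gronwall's inequality and Step 2 finish the proof. ∎

Put $E(t,x)=\max_{k\in\mathcal B}e^{k\cdot x+M(k)t}$. For $s>0$, $E(-s,y)$ equals $e^{|y|-s}$ if $|y|\ge s$, and $e^{sI(y/s)}$ if $|y|\le s$.

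**Proposition 2.11.** *For all $(t,x)$, $\|u(t,x)\|\le\epsilon(\ell+|t|)^qE(t,x)$.*

*Proof.* Let $T=\ell^2+|t|$. As in Step 1,

$$\|u(-T,y)\|\le C\int e^{-c_0|y-z|^2}\|u(-T-1,z)\|\,dz.$$

For $|y|\le2T$ and $|z-y|\le T$, (2.4) gives $\|G(T+1,z)\|\ge c_0T^{-N/2}e^{-TI(y/T)-C|y-z|}$. So Lemma 2.10 and (2.5) give $\|u(-T,y)\|\le\epsilon T^qe^{TI(y/T)}$ for $|y|\le2T$. By (2.1), $e^{TI(y/T)}\le CE(-T,y)$ for $|y|\le T+\ell$. For larger $|y|$ we have $\epsilon E(-T,y)=e^{|y|-T-\ell}\ge1$.

Let $h_*=\int_{\mathcal B}e_k\,dk$. Integrating near the maximizing $k$ gives $h_*(-T,y)\ge c_0(T+|y|)^{-N}E(-T,y)\mathbf 1$. After enlarging $q$, we conclude that $u(-T,\cdot)\le h(-T,\cdot)$, where $h=\epsilon T^qh_*$.

Put $\epsilon_1=\|h(t,x)\|$. Then $\epsilon_1\le C\epsilon T^qE(t,x)$ and $\log(1/\epsilon_1)\le CT$. Moreover,

$$\|h(t+t',x+x')\|\le\epsilon_1e^{(|x'|+t')_+}\qquad(t'\le0).$$

Let $b=\log(1/\epsilon_1)-C\log T$ with $C$ large. If $b\ge C_0$, Lemma 2.9 applies at $(t,x)$ and gives $\|u(t,x)\|\le2\epsilon_1+Cbe^{-b}\le\epsilon_1T^{C'}$. If $b<C_0$, this bound is trivial. ∎

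From now on, for $s\ge0$, we write

$$\xi=|y|-s-\ell,\qquad T_0=\ell^{7/4},\qquad G^\tau(s,y)=e^{-\tau}G(s+\tau,y).$$

Inside integrals over $y$, $u$ stands for $u(-s,y)$.

**Lemma 2.12.** *There is $C_1$ such that the following hold for $\tau\in\{0,2\ell\}$.*

(a) *For $s\ge T_0$,*
$$\int_{|\xi|\ge C_1\log s}\|G^\tau\|\,\|u\|^2dy+\int_{\xi\ge C_1\log s}\|G^\tau\|\,\|u\|\,dy\le\epsilon s^{-3}.$$

(b) *For $0<s\le T_0$, $\int\|G^\tau\|\,\|u\|^2dy\le\epsilon\ell^{-3}$. Also $\epsilon^2\|h^0(2\ell,0)\|\le\epsilon\ell^{-3}$.*

*Proof.* For $s+\tau\ge1$, (2.2) gives $\|G^\tau\|\le C/E(-s,y)$. With Proposition 2.11 and (2.1), this yields

$$\|G^\tau\|\le C\epsilon e^{-\xi},\qquad\|G^\tau\|\,\|u\|\le C\epsilon(s+\ell)^q,\qquad\|u\|\le(s+\ell)^qe^{M(0)\xi}\ \ (\xi\le0).$$

These three bounds give (a).

In (b), the region $|y|\le s$ contributes at most $\epsilon^2\ell^C$. So does the whole integral when $\tau=0$ and $s\le1$, by (2.3).

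In the remaining cases $|y|\ge s$, so $\|u\|\le\ell^C\min\{1,e^\xi\}$. Apply (2.2) with $k=\lambda\hat y$, where $\lambda=1+\ell^{-7/8}$ if $\tau=0$ and $\lambda=1-\ell^{-7/8}$ if $\tau=2\ell$. Since $M(\lambda)\le\lambda+C\ell^{-7/4}$,

$$\|G^\tau\|\le C\epsilon\,e^{(\lambda-1)(\tau-\ell)-\lambda\xi}=C\epsilon\,e^{-\ell^{1/8}}e^{-\lambda\xi}.$$

Integration gives the first assertion. The case $s=0$, $\tau=2\ell$ gives the second. ∎

**Lemma 2.13.**

(a) *If $u_j\in\mathcal E$ and $0<\|u_j(0,0)\|\to0$, then a subsequence of $u_j/\|u_j(0,0)\|$ converges in $C^{1,2}_{\rm loc}$ to $h_\mu$, for a probability measure $\mu\in\mathcal M$.*

(b) *Uniformly on $\mathcal E$, $u_i\asymp\|u\|$. Also $u(t+s,x+y)\ge u(t,x)$ whenever $|y|\le s$.*

(c) *Every front of speed $1$ is a translate of $\phi$.*

*Proof.* (a) Take $T=\sqrt\ell$. By Proposition 2.11, (2.3) and (2.11), $u=h^T+O(\epsilon^2\ell^Ce^{CT})$ on compact sets. In the integral defining $h^T$, the region $|y|\ge T+T^{3/4}$ contributes $o(\epsilon)$. This follows from Proposition 2.11 and (2.2) with $k=(1+T^{-1/2})\hat y$.

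On the remaining region (2.5) applies. So $u/\epsilon=(1+o(1))\int e_k\,d\mu_T+o(1)$, where $\mu_T$ is the image of $\epsilon^{-1}\|G(T,y)u(-T,y)\|\,dy$ under $y\mapsto k(y/T)$. Its mass tends to $1$, and its support lies in $\{|k|\le1+o(1)\}$. Weak compactness and parabolic estimates give (a).

(b) The first assertion follows from (a), compactness and Lemma 2.1(b).

Fix $|y|\le s$ and $\tau_0>0$. Note that $k\cdot y+M(k)s\ge0$ for every $k$. So (a) gives $\delta_1$ such that, if $\|u(t,x)\|\le\delta_1$ and $\tau\in[\tau_0,2\tau_0]$, then both $u(t+\tau,x)$ and $u(t+s+\tau,x+y)$ are at least $u(t,x)$.

For any $\tau\ge\tau_0$, join $(t,x)$ to $(t+s+\tau,x+y)$ by such steps, making the displacement $(s,y)$ in the first one. Along this chain $u$ increases until its norm exceeds $\delta_1$. After that it stays above $c_0\mathbf 1$, by Lemma 2.1(a). Thus Lemma 2.8 applies to $\tilde u=u(\cdot+s,\cdot+y)$.

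(c) Expand another front $\tilde\phi$ as in (2.6). If its coefficient $a$ vanished, Lemma 2.8 would place $\tilde\phi$ below every translate of $\phi$, which is impossible. So $\tilde\phi\sim\phi$ at $-\infty$ after a translation. Lemma 2.8, applied in both directions, gives $\tilde\phi=\phi$. ∎

### 2.5 A substitute for the KPP inequality

We have no sign condition on $g$. The next lemma shows that $w_*\cdot g(u)$ is positive up to terms that almost vanish when tested against $G$.

**Lemma 2.14.** *Put $V=w_*\cdot u$. There are $\alpha,C_2>0$ and a $C^1$ function $Q$ with $|Q(V)|\le CV^2$ such that, for all $u\in\mathcal E$ and $|\theta|=1$,*

$$w_*\cdot g(u)+(\partial_t-1)Q(V)+C_2(\partial_t-\theta\cdot\nabla)V^2\ge\alpha V^2.\tag{2.13}$$

*Proof.* Choose $C_3$ with $|w_*\cdot g(u)|\le(C_3-1)V^2$. Since $\phi'\gg0$, we may define $Q$ through $\tilde Q(r)=Q(w_*\cdot\phi(r))$. Put $\tilde Q=C_3(w_*\cdot\phi)^2$ for $r\le-L$, and $\tilde Q=-C_3(w_*\cdot K)^2$ for $r\ge L$. Since $\phi'\sim\phi$ at $-\infty$, for large $L$ the inequality

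$$(e^{-r}\tilde Q)'>-e^{-r}w_*\cdot g(\phi)\tag{2.14}$$

holds for $|r|\ge L$.

As $L\to\infty$, the increment of $e^{-r}\tilde Q$ over $[-L,L]$ tends to $0$. The integral of the right side of (2.14) tends to $-aM''(1)/2<0$, by (2.7) and (H3). So for large $L$ we can extend $\tilde Q$ to a $C^1$ function satisfying (2.14) on $\mathbb R$.

Suppose that (2.13) fails at the origin for $C_2=j$, $\alpha=1/j$, $u=u_j$ and $\theta=\theta_j$. We may assume that $u_j\to u$ and $\theta_j\to\theta$. By Lemma 2.13, the third term is nonnegative and the first two are $O(V_j^2)$. Hence $(\partial_t-\theta_j\cdot\nabla)V_j=o(V_j)$ at the origin. There are three cases.

- If $u\equiv K$, the first two terms sum to at least $V_j^2$ for large $j$.
- If $u\equiv0$, the measure of Lemma 2.13(a) is carried by $\{M(k)=\theta\cdot k\}=\{\theta\}$. So $\partial_tV_j/V_j\to1$, and the first two terms sum to at least $(1+o(1))V_j^2$.
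- Otherwise $(\partial_t-\theta\cdot\nabla)u$ is a bounded nonnegative solution of the system linearized at $u$, and it vanishes at the origin. It is therefore identically zero. Since $|\nabla u_i|\le\partial_tu_i$, $u$ is a front of speed $1$ in the direction $\theta$. By Lemma 2.13(c) and (2.14), the sum of the first two terms has a positive limit.

Each case is a contradiction. ∎

**Lemma 2.15.** *Put $Y(T)=\epsilon+\int_0^TJ(s)\,ds$. Then $X(T)\asymp Y(T)$ for $T\ge T_0$.*

*Proof.* The bound $X\le CY$ follows from $|X'|\le CJ$. For the converse, let $\chi$ be a cutoff supported in $(1/2,2)$ and equal to $1$ near $1$. Put

$$\Psi(s,y)=\chi(|y|/s)\,\gamma(1)\,s^{-N/2}e^{-sI(y/s)}.$$

For $s\ge T_0$ and $|\xi|\le C_1\log s$, we have $|y|/s=1+o(1)$ as $\ell\to\infty$, uniformly. On this set,

$$\partial_s\Psi=(1+o(1))\Psi,\qquad\operatorname{div}(\hat y\Psi)=-(1+o(1))\Psi,\qquad\mathbf 1^{\mathsf T}G=(w_*^{\mathsf T}+o(1))\Psi.$$

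Elsewhere $\Psi$ and its first derivatives are $O(\|G\|)$, so Lemma 2.12(a) applies.

Multiply (2.13), taken at $(-s,y)$ with $\theta=\hat y$, by $\Psi$. Integrate over $y$ and over $T_0\le s\le T$. By (2.11), the first term gives $X(T)-X(T_0)$, up to $o(1)\int_{T_0}^TJ+o(\epsilon)$. After integration by parts, the other two terms give errors of the same size and boundary terms bounded by $C(J(T)+J(T_0))$. Therefore

$$c_0\int_{T_0}^TJ+X(T_0)\le X(T)+CJ(T)+CJ(T_0)+o(\epsilon).$$

By Lemma 2.12(b), $X(T_0)=\epsilon+o(\epsilon)$ and $J(T_0)+\int_0^{T_0}J=o(\epsilon)$. By (2.5) and Lemma 2.12(a), $J(T)\le CX(T)+o(\epsilon)$. Hence $Y(T)\le CX(T)$. ∎

### 2.6 The tail estimate

We now subtract an image source from the kernel. Put

$$Z(s)=h^s(0,0)-\epsilon^2h^s(2\ell,0)=\int(G-G^{2\ell})u\,dy,\qquad\omega(s)=\max\{1,\sqrt s/\ell\}.$$

**Proposition 2.16.** *For $T\ge T_0$,*

$$Y(T)\le C\epsilon\,\omega(T),\qquad\|Z(T)-u(0,0)\|\le C\epsilon\,\ell^{-1/2}.$$

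*Proof. Step 1: the kernel.* Let $s\ge T_0$ and $|y|\le2s$. By (2.4), (2.1) and the midpoint rule,

$$\log\frac{G^{2\ell}_{ij}}{G_{ij}}=\int_s^{s+2\ell}\big[M(k(y/r))-1\big]dr+O\Big(\frac\ell s\Big)=\frac{2\beta\ell\xi}{s+\ell}+O(\ell s^{-6/7}),\tag{2.15}$$

with $\beta\asymp1$. Here we used $\ell^3/s^2\le\ell s^{-6/7}$. We also record that

$$\ell s^{-6/7}\omega(s)\le\ell^{-1/2}(s/T_0)^{-5/14}.\tag{2.16}$$

By (2.15), $\|G-G^{2\ell}\|\le C\ell s^{-6/7}\|G\|$ for $|\xi|\le C_1\log s$. So (2.11) and Lemma 2.12 give

$$\|Z(T)-u(0,0)\|\le C\epsilon\ell^{-1}+C\int_{T_0}^T\ell s^{-6/7}J(s)\,ds.\tag{2.17}$$

*Step 2: the mass away from the boundary.* Fix a small $\delta>0$, and let $\ell$ be large in terms of $\delta$. By (2.15),

$$G-G^{2\ell}\ge\frac{c_0\delta}{\omega(s)}\,G\ \ (\xi\le-\delta\sqrt s),\qquad G-G^{2\ell}\ge-C\ell s^{-6/7}G\ \ (\xi\le C_1\log s).$$

Let $X_\delta(s)$ be the part of the integral $X(s)$ over the shell $|\xi|\le\delta\sqrt s$. With Lemma 2.12(a) and (2.16), we obtain

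$$X(s)\le X_\delta(s)+C\delta^{-1}\omega(s)\|Z(s)\|+C\delta^{-1}\ell^{-1/2}Y(s).\tag{2.18}$$

*Step 3: the mass in the shell.* Let $T\ge T_0$, $T\le s\le2T$ and $s<r\le4T$. For $|z|\le2r$, apply (2.2) with $k=k(z/r)$ to both factors below, and then use (2.4). For some point $y_0$,

$$\|G(s,y)\|\,\|G(r-s,z-y)\|\le C\|G(r,z)\|\,(r-s)^{-N/2}e^{-|y-y_0|/\sqrt{r-s}}.$$

The integral of the right side over the shell is at most $C\delta\sqrt{T/(r-s)}\,\|G(r,z)\|$. For $|z|\ge2r$, (2.2) with $k=\hat z$ bounds the integral of the left side by $Ce^{r-|z|}$.

Insert the formula

$$u(-s)=S(4T-s)u(-4T)-\int_s^{4T}S(r-s)g(u(-r))\,dr$$

into $X_\delta(s)$. This gives

$$X_\delta(s)\le C\delta\Big(\epsilon+X(4T)+\int_s^{4T}\sqrt{\frac T{r-s}}\,J(r)\,dr\Big).$$

So the mean of $X_\delta$ over $[T,2T]$ is at most $C\delta Y(4T)$.

*Step 4: iteration.* By Lemma 2.15, $Y(T)\le CX(s)$ for $s\in[T,2T]$. Averaging (2.18) gives

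$$Y(T)\le C\delta^{-1}\omega(T)\sup_{[T,2T]}\|Z\|+C(\delta+\delta^{-1}\ell^{-1/2})Y(4T).$$

Put $T_j=4^jT_0$ and $y_j=\max_{i\le j}Y(T_i)/\omega(T_i)$. By (2.16) and (2.17),

$$\|Z(s)-u(0,0)\|\le C\ell^{-1/2}y_{j+1}\qquad(T_0\le s\le T_{j+1}).\tag{2.19}$$

Hence

$$y_j\le C\delta^{-1}\epsilon+C(\delta+\delta^{-1}\ell^{-1/2})\,y_{j+1}.$$

By Lemma 2.10, $y_j=O(4^{(q+1)j})$ as $j\to\infty$, with $q$ independent of $\delta$ and $u$. Choose $\delta$, and then $\epsilon_0$, so that the coefficient of $y_{j+1}$ is at most $4^{-q-2}$. Iterating gives $y_j\le C\epsilon$ for all $j$. Together with (2.19), this proves the proposition. ∎

### 2.7 Proofs of Theorem 2.5 and Corollary 2.6

**Proof of Theorem 2.5.** Part (iv) follows from Lemma 2.13(b).

*Existence of the trace.* The definition in (i) commutes with translations. So we may assume that $0<\|u(0,0)\|\le\epsilon_0$; the solution $0$ has trace $0$. Put $H^T=(1-\partial_t)h^T$. Let $\nu_T\in\mathcal M$ be the image under $y\mapsto k=k(y/T)$ of

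$$(1-M(k))\,\|G(T,y)u(-T,y)\|\,\mathbf 1_{\{|y|\le T\}}\,dy.$$

Let $(t,x)$ range over a compact set, and let $T$ be large. By (2.4) and (2.5), for $|y|\le2T$ and $z\ge0$,

$$(G-\partial_sG)(T+t,y-x)z=\big(1-M(k)+O(1/T)\big)\|G(T,y)z\|\,e_k(t,x).$$

For $|y|\ge2T$ we use (2.3). On the set $\big||y|-T\big|\le\ell+C_1\log T$ we have $|1-M(k)|\le C(\ell+\log T)/T$. So (2.11) and Lemma 2.12(a) give

$$\|\partial_TH^T\|\le C\,\frac{\ell+\log T}T\,J(T)+CT^{-3},\qquad\|H^T-h_{\nu_T}\|\le C\,\frac{\ell+\log T}T\,X(T)+CT^{-3}.$$

By Proposition 2.16, $X(T)+Y(T)\le C\sqrt T$. Summing over dyadic intervals shows that $H^T$ converges locally uniformly. The convergence is uniform over all $u$ for which $\ell$ is bounded.

The masses $\|h_{\nu_T}(0,0)\|$ are therefore bounded, and every weak limit $\nu$ of $\nu_T$ satisfies $h_\nu=\lim H^T$. Thus $\nu_T\to\nu$, and (i) holds.

Since $Z(T)=\int_0^{2\ell}e^{-\tau}H^T(\tau,0)\,d\tau$, Proposition 2.16 gives (2.8) for every $u\in\mathcal E$, with $\nu=\operatorname{tr}u$. In particular, only $u=0$ has trace $0$.

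*Order.* If $u\le\tilde u$, then $\nu_T\le\tilde\nu_T$, so $\nu\le\tilde\nu$.

Conversely, let $0\ne\nu\le\tilde\nu$ and fix $\tau_0>0$. Consider a point where $\epsilon=\|u\|$ is small, and put $\tilde\epsilon=\|\tilde u^{\tau_0}\|$ there. If $\tilde\epsilon\ge C\epsilon$ for a large $C$, then $\tilde u^{\tau_0}\ge u$ by Lemma 2.13(b).

Otherwise $\log(1/\tilde\epsilon)\ge\ell-C$. The integral in (2.8) equals $\int W_\ell(k)e_k\,d\nu$, where

$$W_\ell(k)=\int_0^{2\ell}e^{-\tau(1-M(k))}d\tau.$$

This weight is increasing and concave in $\ell$, and it vanishes at $\ell=0$. So $W_{\ell-C}\ge(1-C/\ell)W_\ell$. Applying (2.8) to both solutions gives, at our point,

$$\tilde u^{\tau_0}\ge\big(1-O(\ell^{-1/2})\big)e^{M(0)\tau_0}u\ge u.$$

Since $\tilde u$ is nondecreasing in time, Lemma 2.8 gives $u\le\tilde u$. In particular $\operatorname{tr}$ is injective.

*Continuity.* Let $u_j\to u$ in $\mathcal E$, and translate so that $\|u(0,0)\|<\epsilon_0$. If $u=0$, then (2.8) shows that the masses of $\operatorname{tr}u_j$ tend to $0$. If $u\ne0$, then $H^T$ depends continuously on $u$ for fixed $T$, and its convergence as $T\to\infty$ is uniform in $j$. Thus $h_{\operatorname{tr}u_j}\to h_{\operatorname{tr}u}$, and so $\operatorname{tr}u_j\to\operatorname{tr}u$.

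*Properness.* Suppose that the traces $\nu_j$ of $u_j$ have bounded mass and that $u_j\to K$. Fix a small $\epsilon_1$, and choose $t_j$ with $\|u_j(t_j,0)\|=\epsilon_1$. By monotonicity in time, $t_j\to-\infty$. But (2.8) gives

$$\epsilon_1\le4\log(1/\epsilon_1)\,e^{M(0)t_j}\,\nu_j(\mathcal B)\to0,$$

a contradiction. So solutions whose traces have bounded mass form a relatively compact subset of $\mathcal E$. Hence $\operatorname{tr}$ has closed range and a continuous inverse on its range.

*Surjectivity.* Apply Theorem 2.7 with $c=1$. By (2.9) and (2.10), the functions $h^T$ of $u_\mu$ converge to $h_\mu$ locally uniformly, and so in $C^{1,2}_{\rm loc}$. Thus $\operatorname{tr}u_\mu=(1-M(k))\mu$. The range therefore contains all measures with compact support in the open ball. These are dense in $\mathcal M$, which proves (ii) and (iii).

*The converse.* Let $u$ have trace $\delta_\theta$, with $|\theta|=1$. By (i) and the order isomorphism, $u$ is nondecreasing in $t$ and invariant under the translations with $s+\theta\cdot y=0$. By Lemma 2.1, it is a front of speed $1$.

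If $a=0$ in (2.6), then $\|u(-T,y)\|\le Ce^{\theta\cdot y-T}$. By (2.3), (2.4), and (2.2) with $k=\theta$,

$$\|H^T(0,0)\|\le C\int_{|y|\le2T}\frac{1+|y-T\theta|}T\,\|G(T,y)\|\,e^{\theta\cdot y-T}dy+o(1)\to0.$$

This contradicts $\operatorname{tr}u=\delta_\theta$. Hence $a>0$, which is (H3). ∎

**Proof of Corollary 2.6.** (a) By (i) and (ii), $U_\nu$ is invariant under the translation $(s,y)$ exactly when $k\cdot y+M(k)s=0$ on $\operatorname{supp}\nu$. Also, for $c\ge1$ the equation $M(\lambda)=c\lambda$ has exactly one root in $(0,1]$. Together with (iv) and Lemma 2.1, this gives (a).

(b) A measure dominates each $a_j\delta_{k_j}$ exactly when it dominates their sum. Now apply (ii).

(c) Finite sums of point masses are dense in $\mathcal M$. ∎

## 3 Entire solutions for non-cooperative systems

Following [13], we place the system between two cooperative ones. Let $0\ll K^-\le K^+$. Let $f,f^\pm\in C^2([0,K^+],\mathbb R^m)$ satisfy $f^-\le f\le f^+$ and have the same Jacobian at $0$. Assume that $f^\pm$ are cooperative on $[0,K^+]$ and satisfy (H1)–(H3) on $[0,K^\pm]$. Write $U^\pm_\nu$ for their entire solutions.

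**Theorem 3.1.** *For every $\nu\in\mathcal M$, system (1.1) has an entire solution $u$ with $U^-_\nu\le u\le U^+_\nu$. Different measures give different solutions.*

*Proof.* First let $\nu=(1-M(k))\mu$ have compact support in the open ball. Start the systems for $f^-$, $f$ and $f^+$ at time $-n$ from $K^-\wedge h_\mu$, $K^-\wedge h_\mu$ and $K^+\wedge h_\mu$, respectively. The three solutions remain ordered, by the comparison principle of [13, Lemma 3.1]. The outer two converge to $U^\pm_\nu$, by the proof of Theorem 2.7. A subsequential limit of the middle one is the required solution.

General $\nu$ follows by approximation, using Theorem 2.5(ii) and parabolic compactness.

Finally, the measures $\nu_T$ of Section 2.7 are defined through the common linearization and are monotone in the solution. So those of $u$ converge to $\nu$, and $u$ determines $\nu$. ∎

Unlike [13, Theorem 3.5], this allows critical fronts and infinite superpositions. It does require smoother auxiliary nonlinearities and (H2).

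## 4 Applications

### 4.1 A buffered system

As in [13, Section 4.1], let $k_1,k_2,b>0$ and

$$f(u)=\big(u_1(1-u_1)+k_1u_2-k_2u_1(b-u_2),\ -k_1u_2+k_2u_1(b-u_2)\big),\qquad K=\Big(1,\frac{k_2b}{k_1+k_2}\Big).$$

Here $\det A=-k_1<0$, while $f'(K)$ has negative trace and determinant $k_1+k_2$. So (H1) and (H2) hold, and Theorem 2.7 applies for all parameter values. The existence result in [13] required $d_1\ge d_2$, $k_2b<1$ and $k_1\ge k_2$.

Moreover $g(u)=(u_1(u_1-k_2u_2),\,k_2u_1u_2)$, so (L) holds if $v_{*1}\ge k_2v_{*2}$. Those three restrictions imply this inequality [13, Section 4.1]. Whenever it holds, Theorem 2.5 describes all of $\mathcal E$.

### 4.2 An epidemic model

Let $f(u)=(-u_1+\gamma u_2,\,-\beta u_2+\varphi(u_1))$, where $\beta,\gamma>0$ and $\varphi\in C^2([0,K_1])$ is nondecreasing. Assume that $\gamma\varphi(r)-\beta r$ is positive on $(0,K_1)$ and has simple zeros at both ends. Then (H1) and (H2) hold with $K=(K_1,K_1/\gamma)$, and Theorem 2.7 applies. If also $\varphi(r)\le\varphi'(0)r$, then (L) holds and Theorem 2.5 applies.

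### 4.3 A population model with a weak Allee effect

Let $m=1$, $D=1$ and $f(u)=u(1-u)(1+\rho u)$ with $\rho\ge0$, as in [6]. In the original variables the linear speed is $2$. For $\rho>1$, $f$ is not concave and violates $f(u)\le u$.

If $\rho<2$, the orbit of $\phi''-2\phi'+f(\phi)=0$ that ends at $(1,0)$ stays in the region $0<\phi'<\phi(1-\phi)$. So it is a front. If its coefficient $a$ in (2.6) vanished, then near $-\infty$

$$\phi'=\phi-(\rho-1)\phi^2+o(\phi^2)>\phi(1-\phi),$$

a contradiction. Hence (H3) holds.

If $\rho=2$, the front of speed $2$ is $(1+e^{-\xi})^{-1}$. If $\rho>2$, there is no front of speed $2$ [6]. So the classification of Theorem 2.5 holds exactly when $\rho<2$.

## 5 Conclusion and discussion

Under (H1) and (H2), the trace identifies the entire solutions with the finite measures on a ball, preserving order, precisely when the critical front is pulled. In that case every entire solution is a limit of finite superpositions of fronts and a SIS.

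Several cases remain open. When (H3) fails, in particular for pushed fronts, Theorem 2.7 still gives an infinite-dimensional family, but we do not describe all of $\mathcal E$. We have not treated a reducible $f'(0)$ or the case $s(f'(K))=0$, both of which the existence theorem of [13] allows. Finally, we do not prove that the solution in Theorem 3.1 is unique, since our uniqueness argument needs a comparison principle.
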